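# Controllability implies mixing for noises with long memory: sharp rates in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shirikyan proved that a controllable system on a compact manifold, driven by independent decomposable noise, mixes exponentially in total variation. We keep his controllability hypotheses and remove independence and compactness. For a stationary Gaussian sequence with spectral density bounded above and below, mixing is still exponential, even if the correlations are not summable. For fractional noise on a compact manifold the rate is $\exp(-ct^{2H})$ if $H\le1/2$ and $\exp(-ct^{2-2H}\log t)$ if $H>1/2$. Both rates are optimal within the class of controllable systems. For dissipative fractional SDEs in $\mathbb R^d$, the known rate $t^{-1/8+\varepsilon}$ improves to $\exp(-ct^{2\min(H,1-H)})$.

## 1. Introduction

We study the system
$$u_k=S(u_{k-1},\eta_k),\qquad k\ge1,\tag{1}$$
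on a manifold $X$, driven by a stationary sequence $\eta=(\eta_k)_{k\in\mathbb Z}$.

### Known results

*Independent noise.* Shirikyan [S, Theorem 1.1] proved exponential mixing in total variation under three assumptions:

- $X$ is compact;
- the system is approximately controllable to a point and solidly controllable from it;
- the $\eta_k$ are i.i.d. with a decomposable law whose finite-dimensional projections have positive continuous densities.

Non-compact spaces and other independent noises are treated in [R, NR, MNR].

*Dependent noise.* Kuksin and Shirikyan [KS], and Gao and Kuksin [GK], prove exponential mixing for dissipative systems with bounded dependent noise. In the non-Markovian case they assume that the noise forgets its past exponentially fast and that $D_\eta S$ is onto at every point. An application to Gaussian forces with fast decaying correlations is announced in [GK].

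For Gaussian sequences, Hairer [H2] gave uniqueness criteria and Varvenne [V] obtained polynomial rates. For exponentially decaying memory, her theorem gives $O(n^{-p})$ for every $p$.

*Fractional Brownian motion.* For dissipative equations with invertible noise coefficient, the best general rate I know of is $t^{-1/8+\varepsilon}$ for $H>1/4$, and $t^{-H(1-2H)+\varepsilon}$ for $H\le1/4$. It is due to Hairer [H1] for additive noise. Fontbona and Panloup [FP], and Deya, Panloup and Tindel [DPT], extended it to multiplicative noise with $H>1/3$.

Faster rates are known for additive noise when the drift has no repulsive region [PR], or only a weakly repulsive one [LS]. For hypoelliptic equations, Hairer and Pillai [HP] proved uniqueness of the stationary solution, without a rate.

### What is new

- Theorem 1 contains [S, Theorem 1.1] and gives an explicit rate for noises with long-range dependence.
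- Theorems 2 and 3 give exponential or stretched exponential rates for Gaussian and fractional noise. They need no contractivity and cover hypoelliptic systems.
- Theorem 4 gives matching lower bounds.

We do not cover the bounded noises of [KS, GK]. For the special drifts of [LS], the exponential rate obtained there is better than our general one.

### Method

A Hubbard–Stratonovich transformation, used similarly for spin systems in [BB], turns (1) into a Markov chain in a random environment (on such chains see [GR]). The randomness left to this chain can vanish as the time horizon grows, so a uniform Doeblin condition is not available. The main step, in Section 3, replaces that condition by a variance inequality obtained by resampling one site of the environment.

## 2. Results

We write $\mathcal D$ for the law and $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$. Positive constants $c,C$ may change from line to line. They never depend on time or on the initial condition.

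**The noise space.** Usually the $\eta_k$ take values in a separable Banach space $E$, and $F_1\subset F_2\subset\cdots$ are finite-dimensional subspaces with dense union $\mathcal U$. The letter $F$ always denotes one of the $F_j$. It carries a Euclidean norm and a bounded projection $\pi_F:E\to F$.

To include rough paths we allow slightly more. The space $E$ may be any Polish space on which the vector space $\mathcal U=\bigcup F_j$ acts, by $\zeta\mapsto\zeta+v$. We then require that:

- the action $E\times F\to E$ and the map $\pi_F:E\to F$ are continuous, and $\pi_F(\zeta+v)=\pi_F\zeta+v$;
- almost surely $\eta_0$ lies in the Borel set $E_0=\{\zeta:\zeta+\mathcal U\text{ is dense in }E\}$.

In the Banach case $E_0=E$.

**The system.** The map $S:X\times E\to X$ is continuous. For each $F$, the derivative $D_FS(u,\zeta)$ of $F\ni v\mapsto S(u,\zeta+v)$ at $0$ exists and is continuous in $(u,\zeta)$.

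**(C)** There are $\hat u,\hat\zeta,F$ such that $D_FS(\hat u,\hat\zeta)$ is onto. For each neighbourhood $U$ of $\hat u$ there is $l$ such that every point of $X$ can be steered into $U$ in exactly $l$ steps.

**(L)** We have $V(S(u,\zeta))\le\theta V(u)+G(\zeta)$. Here $0<\theta<1$, the function $V\ge0$ is continuous with compact sublevel sets, $G\ge0$, and $\mathbb EG(\eta_0)<\infty$. If $X$ is compact we take $V=G=0$.

**The noise.** Let $\Lambda_n,\Gamma_n\ge1$ be non-decreasing sequences.

**(N)** For each $F$ there are $a\ge1$ and a positive continuous function $\rho$ on $F$ such that the following holds for all $n$. Put $x_k=\pi_F\eta_k$, $y_k=\eta_k-x_k$, and
$$w=\big(y_1,\dots,y_n,(\eta_j)_{j\notin[1,n]}\big).$$
Given $w$, the vector $x=(x_1,\dots,x_n)$ has a density proportional to
$$\exp\Big(-\tfrac12\langle Ax,x\rangle+\langle b,x\rangle\Big)\prod_{k=1}^n\rho(x_k).\tag{2}$$
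Here $b=b(w)$ is arbitrary. The matrix $A=A(w)$ is symmetric, $0\le A\le a\Lambda_n$, and its diagonal blocks satisfy $A_{kk}\le a$.

**(T)** For each $\delta>0$ there are a compact $K\subset E_0$ and $R\ge1$ with the following property. For each open $O\supset K$ there is $c>0$ such that $\varphi=1_{E\setminus O}+\log_+(G/R)$ satisfies
$$\mathbb E\exp\Big(\gamma\sum_{k=1}^n\varphi(\eta_k)\Big)\le e^{\delta\gamma n}\qquad(n\ge1,\ 0<\gamma\le c/\Gamma_n).$$

**Solutions.** A *solution* is a sequence satisfying (1) such that the conditional law of $u_0$ given $\eta$ depends only on $(\eta_k)_{k\le0}$. These are the generalised initial conditions of [H1]. A solution is *stationary* if the sequence $(u_k,\eta_{k+1})_{k\ge0}$ is stationary. For two solutions put
$$\Delta_n(u,u')=\big\|\mathcal D\big((u_k,\eta_{k+1})_{k\ge n}\big)-\mathcal D\big((u'_k,\eta_{k+1})_{k\ge n}\big)\big\|.$$

We say that (1) *mixes with exponent $r_n$* if it has a stationary solution $\bar u$, unique in law, and every solution satisfies
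$$\Delta_n(u,\bar u)\le Ce^{-cr_n}+\mathbb P\{V(u_0)>e^{cn}\},\qquad n\ge1.$$
The last term vanishes when $X$ is compact.

**Theorem 1.** *Assume (C), (L), and (N) with $\Lambda_n=o(n)$.*

*(a) There is a stationary solution $\bar u$, unique in law, and $\Delta_n(u,\bar u)\to0$ for every solution $u$.*

*(b) If (T) also holds, then (1) mixes with exponent $n/\max(\Lambda_n,\Gamma_n)$.*

Shirikyan's theorem is the case of compact $X$ with $A=0$, $b=0$ and $\Lambda_n=\Gamma_n=1$; see Section 5. Part (a) does not assume that the noise is ergodic.

**Theorem 2.** *Let $E=\mathbb R^p$. Let the components of $\eta$ be independent centred stationary Gaussian sequences with spectral density $f$ on $[-\pi,\pi]$. Assume (C), and (L) with $G$ of polynomial growth.*

*(a) If $1/f$ is integrable, the conclusion of Theorem 1(a) holds.*

*(b) If $c|\omega|^\alpha\le f(\omega)\le C|\omega|^{-\beta}$ with $\alpha,\beta\in[0,1)$, then (1) mixes with exponent $n^{1-\max(\alpha,\beta)}$.*

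*(c) If in (b) $X$ is compact and $\alpha=0<\beta$, then (1) mixes with exponent $n^{1-\beta}\log n$.*

Next let $B^H$ be a two-sided $p$-dimensional fractional Brownian motion, and consider
$$du=Y_0(u)\,dt+\sum_{j=1}^pY_j(u)\,dB^{H,j}.\tag{3}$$
Multiplicative noise is understood in the Young sense for $H>1/2$ and in the geometric rough path sense for $H\le1/2$. Put $\sigma=(Y_1,\dots,Y_p)$. We treat three settings.

1. $X$ is compact, $H\in(1/4,1)$, the $Y_j$ are smooth, and hypothesis (a) of [S, Theorem 2.1] holds. That is, the control system $\dot u=Y_0+\sum_j\zeta^jY_j$ is globally approximately controllable to a point $\hat u$, and $Y_1,\dots,Y_p$ together with the iterated brackets of $Y_0,\dots,Y_p$ span $T_{\hat u}X$.
2. (The setting of [H1].) $X=\mathbb R^p$, $H\in(0,1)$, and $\sigma$ is constant and invertible. The drift is $C^1$, has polynomial growth, and satisfies $\langle Y_0(x)-Y_0(y),x-y\rangle\le C-c|x-y|^2$.
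3. (The setting of [DPT].) $X=\mathbb R^p$ and $H\in(1/3,1/2)$. The matrix $\sigma$ is everywhere invertible, and is bounded with all its derivatives. The drift is smooth and Lipschitz, and $\langle Y_0(x),x\rangle\le C-c|x|^2$.

Define
$$r_H(t)=t^{2H}\quad(H\le\tfrac12),\qquad r_H(t)=t^{2-2H}\log t\quad(H>\tfrac12).$$

**Theorem 3.** *In each setting, (3) has a stationary solution $\bar u$, unique in law. For every solution $u$ and all $t\ge2$,*
$$\big\|\mathcal D((u_{t+s})_{s\ge0})-\mathcal D((\bar u_s)_{s\ge0})\big\|\le
\begin{cases}Ce^{-cr_H(t)}&\text{in setting 1},\\ Ce^{-ct^{2\min(H,1-H)}}+\mathbb P\{|u_0|>e^{ct}\}&\text{in settings 2, 3}.\end{cases}$$

**Theorem 4.** *Let $H\in(0,1)$, $p=1$ and $\eta_k=B^H_k-B^H_{k-1}$. There is a smooth system (1) on the circle, satisfying the controllability hypotheses of [S, Theorem 1.1], such that for $u_0=0$ and $n\ge2$,*
$$ce^{-Cr_H(n)}\le\|\mathcal D(u_n)-\mathcal D(\bar u_0)\|\le Ce^{-cr_H(n)}.$$
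*For $H\le1/2$ it is the time-one map of $du=dB^H$.*

Thus Theorem 3 is sharp in setting 1 when $H\le1/2$. For $H>1/2$ the example is in discrete time, and we do not claim sharpness within the narrower class (3).

## 3. The variance estimate

In this section $r,\Lambda\ge1$ and $\varepsilon\in(0,1]$. We let $B=\{|s|\le r\}\subset\mathbb R^q$, and $\lambda$ is the uniform probability on $B$.

**Lemma 5.** *Let $x$ have density $p(s)=\exp(\psi(s)+\langle\ell,s\rangle)$, where $\ell\in\mathbb R^q$ is arbitrary and the oscillation of $\psi$ on $2B$ is at most $\kappa$. Given $x$, let $z$ be Gaussian with mean $x$ and a fixed covariance $\Sigma\ge(2\Lambda)^{-1}$. Let $x'$ be a conditionally independent copy of $x$ given $z$.*

*Let $f_1,f_2$ be bounded Borel functions with $\|f_{1*}\lambda-f_{2*}\lambda\|\le1-\varepsilon$. Put $M=f_1(x)-f_2(x')$ and $\mathcal E=\mathbb E\operatorname{Var}(M\mid z)$. Then*
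$$\mathbb E[1_B(x)M^2]\le\tfrac12\mathbb EM^2+L\mathcal E,\qquad L=C_q\,r^2e^{3\kappa}\Lambda/\varepsilon,\tag{4}$$
*where $C_q\ge1$ depends only on $q$.*

It is essential that $L$ does not depend on $\ell$.

*Proof.* Put $\mathbf f=(f_1,f_2)$ and $\hat{\mathbf f}(z)=\mathbb E[\mathbf f(x)\mid z]$. Let $e(s)$ be the integral of $|\mathbf f(s)-\hat{\mathbf f}(z)|^2$ over $z\sim\mathcal N(s,\Sigma)$. By conditional independence, $\int ep=\mathcal E$.

If $|s-t|\le\Lambda^{-1/2}$, the distance between $\mathcal N(s,\Sigma)$ and $\mathcal N(t,\Sigma)$ is at most $\pi^{-1/2}<2/3$. Integrate
$$|\mathbf f(s)-\mathbf f(t)|^2\le2|\mathbf f(s)-\hat{\mathbf f}(z)|^2+2|\mathbf f(t)-\hat{\mathbf f}(z)|^2$$
against the common part of these two laws. This gives $|\mathbf f(s)-\mathbf f(t)|^2\le6(e(s)+e(t))$.

If $|s-t|\le2r$, divide the segment into $J=\lceil2r\sqrt\Lambda\rceil$ equal parts. Cauchy–Schwarz gives
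$$|\mathbf f(s)-\mathbf f(t)|^2\le12J\sum_{j=0}^Je\big(s+\tfrac jJ(t-s)\big).\tag{5}$$
Note that $J_*:=12J(J+1)\le144r^2\Lambda$.

Let $D=f_1-f_2$. We claim that
$$\int_BD^2p\le\tfrac18\int D^2p+L'\mathcal E,\qquad L'=2^{q+1}e^{3\kappa+6}J_*/\varepsilon.\tag{6}$$

*Case 1: $r|\ell|\ge\kappa+3$.* Put $v=r\ell/|\ell|$. For $s\in B$ and $0\le\tau\le1$ we have $p(s)\le e^\kappa p(s+\tau v)$, and also $p(s)\le p(s+v)/16$. Hence, by (5),
$$\int_BD^2p\le2\int_BD(s+v)^2p(s)\,ds+4\int_B|\mathbf f(s)-\mathbf f(s+v)|^2p(s)\,ds\le\tfrac18\int D^2p+4J_*e^\kappa\mathcal E.$$

*Case 2: $r|\ell|<\kappa+3$.* Now $\sup_Bp\le e^{3\kappa+6}\inf_Bp$. If $s,t$ are independent with law $\lambda$, the law of $(1-\tau)s+\tau t$ is at most $2^q\lambda$. To see this, condition on the variable with the smaller coefficient. So (5) gives
$$v_*:=\operatorname{Var}_\lambda f_1+\operatorname{Var}_\lambda f_2\le2^{q-1}J_*\int e\,d\lambda.$$
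The laws $f_{1*}\lambda$ and $f_{2*}\lambda$ have a common part of mass at least $\varepsilon$. Let $m_1,m_2$ be their means. Integrating $(m_1-m_2)^2\le2(y-m_1)^2+2(y-m_2)^2$ against the common part gives $\varepsilon(m_1-m_2)^2\le2v_*$. Thus
$$\int D^2d\lambda\le2v_*+2v_*/\varepsilon\le2^{q+1}J_*\varepsilon^{-1}\int e\,d\lambda.$$
Comparing $p$ with a constant on $B$ proves (6).

Finally, $\mathbb E(M-D(x))^2=\mathbb E(f_2(x)-f_2(x'))^2\le2\mathcal E$. Using this twice,
$$\mathbb E[1_B(x)M^2]\le2\int_BD^2p+4\mathcal E\le\tfrac14\int D^2p+(2L'+4)\mathcal E\le\tfrac12\mathbb EM^2+(2L'+5)\mathcal E.\qquad\square$$

**Proposition 6.** *Let $x\in(\mathbb R^q)^n$ have density proportional to (2), with deterministic $A,b$ such that $0\le A\le\Lambda$ and $A_{kk}\le a$. Let $\Phi_k:X\times\mathbb R^q\to X$ be Borel maps. Let $X_k\subset X$ be Borel sets, possibly empty, such that*
$$\|\Phi_k(s,\cdot)_*\lambda-\Phi_k(s',\cdot)_*\lambda\|\le1-\varepsilon\qquad(s,s'\in X_k).$$
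*Let $u,u'$ solve $u_k=\Phi_k(u_{k-1},x_k)$ from two deterministic points. Let $N$ count the $k\le n$ for which $u_{k-1}\notin X_k$ or $x_k\notin B$, and define $N'$ likewise. Define $L$ by (4) with $\kappa=\operatorname{osc}_{2B}\log\rho+4ar^2$. Then, for $0<\gamma\le1/L$,*
$$\|\mathcal D(u_n)-\mathcal D(u'_n)\|^2\le\tfrac12e^{-\gamma n/2}\big(\mathbb Ee^{2\gamma N}+\mathbb Ee^{2\gamma N'}\big).$$

*Proof. Step 1: the environment.* Put $T=2\Lambda-A$. Given $x$, let $h=(h_1,\dots,h_n)$ be Gaussian with mean $b+Tx$ and covariance $T$. The joint density of $(x,h)$ is proportional to
$$\exp\Big(-\tfrac12\langle T^{-1}(h-b),h-b\rangle\Big)\prod_k\rho(x_k)e^{-\Lambda|x_k|^2+\langle h_k,x_k\rangle}.\tag{7}$$
So, given $h$, the $x_k$ are independent, and the law $Q(h_k,\cdot)$ of $x_k$ depends only on $h_k$.

Let $x'$ be a conditionally independent copy of $x$ given $h$, and drive $u'$ by $x'$. This does not change the law of $(u'_n,N')$.

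*Step 2: one site.* Let $\mathcal G_k$ be generated by $(h_j)_{j\ne k}$ and $(x_j,x'_j)_{j<k}$. Put $\Sigma=(T^{-1})_{kk}$. By convexity of $t\mapsto(2\Lambda-t)^{-1}$ on $[0,\Lambda]$,
$$\frac1{2\Lambda}\le T^{-1}\le\frac1{2\Lambda}+\frac A{2\Lambda^2}.$$
Hence $(2\Lambda)^{-1}\le\Sigma\le(1+a/\Lambda)/(2\Lambda)$, and so $0\le2\Lambda-\Sigma^{-1}\le2a$.

As a function of $h_k$, the first factor in (7) is proportional to $\exp(-\frac12\langle\Sigma(h_k-\ell),h_k-\ell\rangle)$, where $\ell$ depends only on $(h_j)_{j\ne k}$. Put $z=\Sigma(h_k-\ell)$. Given $\mathcal G_k$, the density of $(x_k,z)$ is proportional to
$$\rho(x_k)\exp\Big(-\tfrac12\langle(2\Lambda-\Sigma^{-1})x_k,x_k\rangle+\langle\ell,x_k\rangle\Big)\exp\Big(-\tfrac12\langle\Sigma^{-1}(z-x_k),z-x_k\rangle\Big).$$
Thus, given $\mathcal G_k$, the triple $(x_k,z,x'_k)$ is as in Lemma 5, with the stated $\kappa$.

*Step 3: a weighted second moment.* Fix a Borel function $g:X\to[0,1]$. Define
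$$g_n=g,\qquad g_{k-1}(s)=\int g_k(\Phi_k(s,y))\,Q(h_k,dy),\qquad M_k=g_k(u_k)-g_k(u'_k).$$
The function $g_k$ depends only on $h_{k+1},\dots,h_n$. Therefore $f_1=g_k\circ\Phi_k(u_{k-1},\cdot)$ and $f_2=g_k\circ\Phi_k(u'_{k-1},\cdot)$ are determined by $\mathcal G_k$.

We have $M_k=f_1(x_k)-f_2(x'_k)$ and $M_{k-1}=\mathbb E[M_k\mid\mathcal G_k,z]$. So the quantity $\mathcal E$ of Lemma 5 equals $\mathbb E[M_k^2-M_{k-1}^2\mid\mathcal G_k]$.

Let $\chi_k$ be the indicator of the event $\{u_{k-1},u'_{k-1}\in X_k,\ x_k\in B\}$. Then
$$\mathbb E[(\chi_k-\tfrac12)M_k^2\mid\mathcal G_k]\le L\,\mathbb E[M_k^2-M_{k-1}^2\mid\mathcal G_k].\tag{8}$$
If $u_{k-1},u'_{k-1}\in X_k$, this is Lemma 5. Otherwise the left side is non-positive and the right side is non-negative.

Put $W_k=\prod_{j\le k}(1-\gamma(\chi_j-\frac12))>0$, with $W_0=1$. Since $W_{k-1}$ is $\mathcal G_k$-measurable and $\gamma L\le1$, (8) yields
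$$\mathbb E[W_kM_k^2]\ge\mathbb E[W_{k-1}M_{k-1}^2].$$
Also $|M_n|\le1$ and $\sum_k\chi_k\ge n-N-N'$. Hence
$$|\mathbb Eg(u_n)-\mathbb Eg(u'_n)|^2=|\mathbb EM_0|^2\le\mathbb EW_n\le e^{-\gamma n/2}\,\mathbb Ee^{\gamma(N+N')}.$$
The inequality $2st\le s^2+t^2$ finishes the proof. $\square$

## 4. Proof of Theorem 1

Write $S_m(u;\zeta_1,\dots,\zeta_m)$ for the $m$-step map. The next lemma is a uniform version of the minorisation in [S].

**Lemma 7.** *Under (C) there is $m\ge1$ with the following property. For all compact $\mathcal C\subset X$ and $K\subset E_0$ there are $F$, an open $O\supset K$, a number $r_0\ge1$ and a non-zero measure $\nu$ on $X$ such that, for all $u\in\mathcal C$ and $\zeta\in O^m$, the image of Lebesgue measure on $\{v\in F^m:|v|\le r_0\}$ under $v\mapsto S_m(u;\zeta+v)$ dominates $\nu$.*

*Proof.* Choose a subspace $F_*\subset\mathcal U$ on which the derivative in (C) is bijective. Take a small ball $B_*\subset F_*$ about $0$, and then a small open neighbourhood $U\times U'$ of $(\hat u,\hat\zeta)$. By the inverse function theorem with parameters, the maps $B_*\ni z\mapsto S(u,\zeta+z)$, for $(u,\zeta)\in U\times U'$, are injective, have uniformly bounded Jacobians, and cover a common ball. So the images of the uniform law on $B_*$ dominate a fixed non-zero measure $\nu_0$.

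Let $m-1$ be the number of steps that (C) provides for $U$. The set
$$\Omega=\{(u,\zeta)\in X\times E^m:S_{m-1}(u;\zeta_1,\dots,\zeta_{m-1})\in U,\ \zeta_m\in U'\}$$
is open, and its section over every $u$ is non-empty. Since $K\subset E_0$, for each $(u,\zeta)\in\mathcal C\times K^m$ there is $v\in\mathcal U^m$ with $(u,\zeta+v)\in\Omega$. By compactness, finitely many vectors $v^i$ suffice. Choose $F$ containing $F_*$ and all their components.

By continuity and compactness again, there are $s>0$ and an open $O\supset K$ such that each $(u,\zeta)\in\mathcal C\times O^m$ has an index $i$ with
$$(u,\zeta+v^i+t)\in\Omega\quad\text{for all }t\in F^m,\ |t|\le s.$$
Take $t$ uniform in this ball and, independently, $z$ uniform in $B_*$. The random vector $v=v^i+t+(0,\dots,0,z)$ has bounded support and bounded density, uniformly in $i$. Conditioning on $t$ shows that the law of $S_m(u;\zeta+v)$ dominates $\nu_0$. So a multiple of $\nu_0$ serves as $\nu$. $\square$

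**Proposition 8.** *Assume (C) and (N), and let $m$ be as in Lemma 7. For compact $\mathcal C\subset X$ and $K\subset E_0$ there are $F$, an open $O\supset K$, and numbers $c(t)\in(0,1]$, $t\ge0$, with the following property. Put*
$$O_t=O+\{v\in F:|v|\le t\},\qquad N=\#\{1\le k\le n:u_{k-1}\notin\mathcal C\text{ or }\eta_k\notin O_t\},$$
*and define $N'$ likewise. Then any two solutions satisfy*
$$\Delta_n(u,u')^2\le\tfrac12e^{-\gamma n/(4m)}\big(\mathbb Ee^{2\gamma N}+\mathbb Ee^{2\gamma N'}\big)\qquad(n\ge m,\ 0<\gamma\le c(t)/\Lambda_n).\tag{9}$$
*If $\rho\equiv1$, one can take $c(t)=e^{-C(1+t^2)}$.*

*Proof.* Take $F,O,r_0,\nu$ from Lemma 7. Shrink $O$ so that $|\pi_F|\le R_0$ on $O$ for some $R_0$. Realise both solutions with the same noise, with $u_0,u'_0$ conditionally independent given $\eta$.

Apply (N) on $[1,n']$, where $n'=m\lfloor n/m\rfloor$, and condition on $(w,u_0,u'_0)$. Since $w$ contains $(\eta_k)_{k\le0}$, the conditional law of $x$ is still (2).

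Group the times into $\lfloor n/m\rfloor\ge n/(2m)$ blocks of length $m$. The form (2) is preserved, with $\rho^{\otimes m}$ in place of $\rho$. Because $A\ge0$, the new diagonal blocks are at most $ma$.

For block $j$ let $\Phi_j(u,v)=S_m(u;y^{(j)}+v)$, where $y^{(j)}$ lists the $y_k$ of that block. Put $X_j=\mathcal C$ if each of these $y_k$ has the form $\zeta-\pi_F\zeta$ with $\zeta\in O$. Otherwise put $X_j=\emptyset$.

Let $r=r_0+\sqrt m(R_0+t)$ and $q=m\dim F$. By Lemma 7, Proposition 6 applies with $\Lambda=a\Lambda_n$ and $\varepsilon=cr^{-q}$. If $\eta_k\in O_t$ throughout block $j$, then $X_j=\mathcal C$ and the corresponding block of $x$ lies in $B$. So the number of exceptional blocks is at most $N$.

The sequence $(u_k,\eta_{k+1})_{k\ge n}$ is a function of $(u_{n'},w)$. Averaging over the conditioning and using Jensen's inequality gives (9). If $\rho\equiv1$, then $\kappa=4mar^2$, which gives the stated $c(t)$. $\square$

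**Existence.** Consider the laws on $X\times E^{\mathbb Z}$ of the pairs $(u_0,\eta)$ allowed in the definition of a solution. They are characterised by their second marginal and by the identities
$$\mathbb E\big[f(u_0)\big(g(\eta)-\mathbb E[g(\eta)\mid\eta_k,\ k\le0]\big)\big]=0,$$
for bounded continuous $f$ and bounded Borel $g$.

This set of laws is convex. It is weakly closed, because the second marginal is fixed and bounded continuous functions are dense in its $L^1$ space. It is preserved by the continuous map $(u,\eta)\mapsto(S(u,\eta_1),(\eta_{k+1})_k)$.

For a deterministic initial point, (L) gives $\sup_k\mathbb EV(u_k)<\infty$. The Krylov–Bogolyubov averages are therefore tight. Any limit point defines a stationary solution $\bar u$ with $\mathbb EV(\bar u_0)<\infty$.

**Truncation.** Replacing $u_0$ by a fixed point on the event $\{V(u_0)>M\}$ gives another solution. This changes $\Delta_n$ by at most the probability of that event.

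**Proof of (a).** Let $u,u'$ be solutions. By truncation we may assume that $V(u_0)$ and $V(u'_0)$ are bounded. Then $\mathbb EV(u_k)$ and $\mathbb EV(u'_k)$ are bounded in $k$. Given $\delta>0$, take $t=0$ and choose $\mathcal C$ and $K$ so that $\mathbb EN,\mathbb EN'\le\delta n$ for all $n$.

Fix $s>0$. Since $\Lambda_n=o(n)$, the value $\gamma=s/n$ is allowed in (9) for large $n$. By convexity, $e^{2sN/n}\le1+e^{2s}N/n$. Hence
$$\limsup_n\Delta_n(u,u')^2\le e^{-s/(4m)}(1+\delta e^{2s}).$$
The integer $m$ does not depend on $\delta$. Letting $\delta\to0$ and then $s\to\infty$ gives $\Delta_n\to0$. For two stationary solutions $\Delta_n$ is constant in $n$, so their laws coincide.

**Proof of (b).** Choose $\vartheta\in(\theta,1)$ with $\tau:=\log(1/\vartheta)\le1$. Put $\delta=\tau/(32m)$ and take $K,R$ from (T). Apply Proposition 8 with $t=0$ and $\mathcal C=\{V\le R/(\vartheta-\theta)\}$.

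A convex combination is at most the larger of its terms, so (L) gives
$$V(u_k)\le\max\Big(\vartheta V(u_{k-1}),\ \frac{\vartheta\,G(\eta_k)}{\vartheta-\theta}\Big).$$
Thus $u_k\notin\mathcal C$ implies that $\vartheta^kV(u_0)>1$, or that $\vartheta^{k-j+1}G(\eta_j)>R$ for some $1\le j\le k$. Each $j$ accounts for at most $\tau^{-1}\log_+(G(\eta_j)/R)$ values of $k$. Therefore
$$N\le1+\tau^{-1}\Big(\log_+V(u_0)+\sum_{k=1}^n\varphi(\eta_k)\Big).$$

Let $\gamma=c/\max(\Lambda_n,\Gamma_n)$ with $c$ small. If $V(u_0)\le e^{\delta n}$ almost surely, (T) gives
$$\mathbb Ee^{2\gamma N}\le e^2e^{4\delta\gamma n/\tau}=e^2e^{\gamma n/(8m)}.$$
For two such solutions, (9) gives $\Delta_n^2\le e^2e^{-\gamma n/(8m)}$. For large $n$, truncate $u$ and $\bar u$ at the level $e^{\delta n}$ and use $\mathbb P\{V(\bar u_0)>e^{\delta n}\}\le Ce^{-\delta n}$. Small $n$ are absorbed in $C$. $\square$

## 5. Independent and Gaussian noises

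**Lemma 9.** *Suppose that for all $n$ and all Borel $g\ge0$,*
$$\mathbb E\prod_{k=1}^ng(\eta_k)\le\big(\mathbb Eg(\eta_0)^2\big)^{n/2}.\tag{10}$$
*Then (T) holds with $\Gamma_n=1$.*

*Proof.* Since $\mathbb EG(\eta_0)<\infty$ and $\eta_0\in E_0$ almost surely, we can choose $K$ and $R$ so that $\mathbb Ee^{\varphi(\eta_0)}\le e^\delta$ for every $O\supset K$. For $\gamma\le1/2$, (10) and Jensen's inequality bound the expectation in (T) by $(\mathbb Ee^{2\gamma\varphi(\eta_0)})^{n/2}\le e^{\delta\gamma n}$. $\square$

**Recovering [S, Theorem 1.1].** Under the hypotheses of that theorem, solid controllability and Sard's theorem give a point where some $D_FS(\hat u,\cdot)$ is onto; this is Step 2 of the proof in [S]. Approximate controllability gives the rest of (C). Independence and decomposability give (N) with $A=0$ and $b=0$. Independence also gives (10). So Theorem 1(b) yields exponential mixing, uniformly in the initial law.

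**Lemma 10.** *Let $\eta$ be a centred stationary Gaussian sequence in a separable Banach space $E$, with Cameron–Martin space $\mathcal H\subset E^{\mathbb Z}$. Identify $F^n$ with the $F$-valued sequences supported in $[1,n]$.*

*(a) Suppose that for all $F$ and $n$ we have $F^n\subset\mathcal H$ and $|v|_{\mathcal H}^2\le C_F\Lambda_n\sum_k|v_k|^2$ on $F^n$. Then (N) holds with $\rho\equiv1$.*

*(b) Suppose that $G$ has polynomial growth and*
$$\sum_{k=1}^n\|h_k\|\le C\sqrt{n\Gamma_n}\,|h|_{\mathcal H}\qquad(h\in\mathcal H).\tag{11}$$
*Then (T) holds.*

*(c) Suppose that $X$ is compact, (C) holds, and the hypotheses of (a) and (b) hold with $\Lambda_n=1$ and $\Gamma_n=n^\beta$, $0<\beta<1$. Suppose also that*
$$\sum_{k=1}^n\operatorname{dist}(h_k,F_1)\le C\sqrt n\,|h|_{\mathcal H}\qquad(h\in\mathcal H).\tag{12}$$
*Then (1) mixes with exponent $n^{1-\beta}\log n$.*

By duality, (11) says that $\operatorname{Var}\sum_{k=1}^nl_k(\eta_k)\le Cn\Gamma_n$ for all $l_k$ in the unit ball of $E^*$.

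*Proof.* (a) Write $\eta=\xi+\eta^\perp$, where $\xi$ is a standard Gaussian vector in $(F^n,|\cdot|_{\mathcal H})$ independent of $\eta^\perp$. Both $w$ and $\eta^\perp$ record exactly the class of $\eta$ modulo $F^n$. Given $w$, the vector $x$ is therefore a translate of $\xi$. This is (2) with $\langle Av,v\rangle=|v|^2_{\mathcal H}$. By stationarity, $A_{kk}\le C_F\Lambda_1$.

(b) We use Gaussian concentration [B, Chapter 4]: if $|\Psi(\eta+h)-\Psi(\eta)|\le D|h|_{\mathcal H}$ for all $h\in\mathcal H$, then
$$\mathbb Ee^{\gamma\Psi}\le\exp(\gamma\mathbb E\Psi+\gamma^2D^2/2).\tag{13}$$
Choose $K$ and $\delta'>0$ with $\mathbb P\{\eta_0\notin K\}+\delta'\mathbb E\|\eta_0\|\le\delta/2$. Choose $R$ so that $\log_+(G(\zeta)/R)\le\delta'\|\zeta\|$ for all $\zeta$. Any open $O\supset K$ contains an $s$-neighbourhood of $K$, so
$$\varphi(\zeta)\le\min(1,\operatorname{dist}(\zeta,K)/s)+\delta'\|\zeta\|.$$
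The right side is Lipschitz and has mean at most $\delta/2$. By (11) and (13), the expectation in (T) is at most $\exp(\delta\gamma n/2+C\gamma^2n\Gamma_n)$. This proves (T).

(c) Put $\delta=1/(64m)$ and choose $K$ with $\mathbb P\{\eta_0\notin K\}\le\delta$. Apply Proposition 8 with $\mathcal C=X$, and let $O$ contain the $s$-neighbourhood of $K$. There is $C_1$ such that, for $t\ge1$, the conditions $\operatorname{dist}(\zeta,K+F)<s$ and $\|\zeta\|\le t$ imply $\zeta\in O_{C_1t}$. The counts $N,N'$ associated with $O_{C_1t}$ are thus at most
$$\Psi=\sum_{k=1}^n\Big[\min\big(1,\operatorname{dist}(\eta_k,K+F)/s\big)+\|\eta_k\|/t\Big].$$

Take $t^2=c_1\log n$ and $\gamma=c_2t^2n^{-\beta}$. For large $n$ we have $\mathbb E\Psi\le2\delta n$. By (11) and (12), inequality (13) applies with
$$D^2\le Cn(1+n^\beta/t^2)\le2Cn^{1+\beta}/t^2.$$
Hence $\mathbb Ee^{2\gamma\Psi}\le\exp((4\delta+Cc_2)\gamma n)\le e^{\gamma n/(8m)}$ if $c_2$ is small.

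If $c_1$ is small, the constraint $\gamma\le c(C_1t)=e^{-C}n^{-CC_1^2c_1}$ holds for large $n$. Now (9) gives $\Delta_n^2\le e^{-\gamma n/(8m)}$, as required. $\square$

**Proof of Theorem 2.** Take $F_j=E$ for all $j$. Let $\hat v(\omega)=\sum_{k=1}^nv_ke^{ik\omega}$. Parseval's identity and the bound $|\hat v|^2\le n\sum|v_k|^2$ give, for any weight $g\ge0$ and any $M>0$,
$$\int_{-\pi}^\pi|\hat v|^2g\le\Big(2\pi M+n\int_{\{g>M\}}g\Big)\sum_k|v_k|^2.\tag{14}$$
The infimum of the bracket over $M$ is non-decreasing in $n$. It is $o(n)$ if $g$ is integrable. It is $O(n^\alpha)$ if $g\le C|\omega|^{-\alpha}$ with $0\le\alpha<1$: take $M=Cn^\alpha$.

We have $|v|_{\mathcal H}^2=c\int|\hat v|^2/f$ and $\operatorname{Var}\sum_k\langle v_k,\eta_k\rangle=c\int|\hat v|^2f$. Apply (14) with $g=1/f$ and with $g=f$. Lemma 10 then gives $\Lambda_n=o(n)$ in case (a), and $\Lambda_n=n^\alpha$, $\Gamma_n=n^\beta$ in case (b). Theorem 1 proves both cases. Case (c) is Lemma 10(c), since (12) is trivial. $\square$

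## 6. Proof of Theorem 3

Let $Z_k(t)=B^H_{k-1+t}-B^H_{k-1}$ for $t\in[0,1]$. Let $F_j$ consist of the $\mathbb R^p$-valued polynomials of degree at most $j$ that vanish at $0$. Let $\pi_F$ be the $L^2$-orthogonal projection of the path onto $F$. The map $S$ is the time-one map of (3).

### Step 1: the noise space

If $H>1/2$, let $E$ be the closure of $\mathcal U$ in the $\alpha$-Hölder norm, with $1/2<\alpha<H$. In setting 2 with $H\le1/2$, let $E$ be its closure in the uniform norm. In both cases put $\eta_k=Z_k$.

In the remaining cases let $E$ be the closure of the lifts of smooth paths in the $\alpha$-Hölder rough path metric, with $\alpha<H$ close to $H$. We use the following standard facts [FV, Chapters 8–12 and 15].

- The space $E$ is Polish. Translation of rough paths by Lipschitz paths is jointly continuous and extends the addition of smooth paths.
- For smooth compactly supported vector fields, the solution and its Jacobian depend continuously on the initial point and on the rough path.
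- For $H>1/4$, the lifts of the dyadic piecewise linear interpolations of $Z_k$ converge almost surely in $E$. The limit $\mathsf L(Z_k)$ has full support in $E$.

Put $\eta_k=\mathsf L(Z_k)$. The interpolations of a polynomial converge in the Lipschitz norm. So the set of paths on which $\mathsf L$ is defined is invariant under $\mathcal U$, and
$$\mathsf L(Z+v)=\mathsf L(Z)+v\qquad(v\in\mathcal U).\tag{15}$$

We must check that $\eta_1\in E_0$ almost surely. The Cameron–Martin norm of $B^H$ is
$$|h|_{\mathcal H}^2=c_H\int_{\mathbb R}|\widehat{h'}(\omega)|^2|\omega|^{2H-1}d\omega,\tag{16}$$
and smooth paths are dense in $\mathcal H$. If $H\le1/2$ and $h'$ is supported in $[0,1]$, then (16) is at most $C\|h'\|_{L^2}^2$. Hence $\mathcal U$ is dense in the Cameron–Martin space of $Z_1$.

Let $U\subset E$ be open and non-empty. The event that $\mathsf L(Z_1)+\mathcal U$ meets $U$ has positive probability, and by (15) it is invariant under $\mathcal U$. A Borel set invariant under a dense subspace of the Cameron–Martin space has probability $0$ or $1$ [B, Section 2.5]. So this event is almost sure. Letting $U$ run through a countable base proves the claim.

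### Step 2: regularity, (L) and (C)

In setting 2, let $\zeta$ be the driving path and put $z=u-\sigma\zeta$. Then $\dot z=Y_0(z+\sigma\zeta)$, and
$$\tfrac d{dt}|z|^2\le C-c|z|^2+C|Y_0(\sigma\zeta(t))|^2.$$
This gives global existence, and (L) with $V(u)=|u|$ and $G$ of polynomial growth.

In setting 3, the Lyapunov theorem of [DPT, Section 3.2] gives existence on $[0,1]$ for every $\zeta\in E$. It also gives, for some $\mu$,
$$|S(u,\zeta)|^2\le e^{-c}|u|^2+C(1+\|\zeta\|_\alpha^\mu).$$
The rough path norm $\|\eta_0\|_\alpha$ has all moments, so (L) holds.

In all settings, the solution and its Jacobian $J_t$ are continuous in $(u,\zeta)$. In $\mathbb R^p$ this follows by cutting off the coefficients outside a ball containing the given trajectory. For smooth $\zeta$,
$$D_FS(u,\zeta)v=\int_0^1J_1J_t^{-1}\sigma(u_t)v'(t)\,dt.\tag{17}$$
The right side is continuous on $X\times E$. Integrating along the segments $\zeta+sv$ and passing to the limit extends (17) to all $\zeta\in E$.

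In settings 2 and 3, $\sigma$ is invertible, so (17) is onto for large $F$. Any two points can be joined in time one: follow the straight line and solve for the control. Thus (C) holds.

In setting 1, the proof of [S, Theorem 2.1] establishes solid controllability from $\hat u$, for controls $\zeta'\in L^2$. Sard's theorem then gives a control at which the derivative is onto. Surjectivity of the derivative and steering into an open set are both open conditions in $L^2$. Hence the controls and the directions of differentiation can be taken polynomial, and (C) holds.

### Step 3: condition (N)

Let $v\in F^n$, and let $x_{k,i}$ be the coordinates of $v_k$ in a basis of $F$. The corresponding path has derivative $\sum_{k,i}x_{k,i}\phi_i(t-k+1)$, where each $\phi_i$ is a polynomial on $[0,1]$ extended by zero. We have $|\hat\phi_i(\omega)|\le C/(1+|\omega|)$. Since $2H-3<-1$, periodising the weight in (16) gives
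$$|v|_{\mathcal H}^2\le C\sum_i\int_{-\pi}^\pi\Big|\sum_kx_{k,i}e^{\sqrt{-1}\,k\omega}\Big|^2(1+|\omega|^{2H-1})\,d\omega.$$
By (14) and Lemma 10(a), the sequence $(Z_k)$ satisfies (N) with
$$\Lambda_n=n^{\max(0,1-2H)}.$$
In the rough case, (15) shows that $(Z_k)$ and $(\eta_k)$ have the same coordinates $x_k$ and the same conditioning $\sigma$-field. So $(\eta_k)$ satisfies (N) too.

### Step 4: condition (T)

For $H=1/2$ the $\eta_k$ are independent, and Lemma 9 applies.

Let $H<1/2$, and let $W$ be white noise on $\mathbb R^2$. The increment of a component of $B^H$ over an interval $I$ can be represented as
$$c\iint\big(1_I(s)-1_I(t)\big)|s-t|^{H-1}\,W(ds,dt).$$
Indeed, this expression is centred Gaussian and additive in $I$, and its variance is a finite constant times $|I|^{2H}$.

Put $I_k=[k-1,k]$. Then $\eta_k$ depends only on the white noise in the squares $I_i\times I_j$ with $i=k$ or $j=k$. Each square is used by at most two of the $\eta_k$.

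Finner's inequality [F] states that $\mathbb E\prod g_k\le\prod(\mathbb Eg_k^2)^{1/2}$ for non-negative functions $g_k$ of independent variables, provided each variable enters at most two of the $g_k$. This gives (10). So (T) holds with $\Gamma_n=1$.

Now let $H>1/2$. Then (16) is a constant multiple of $\iint|h'(s)-h'(t)|^2|s-t|^{-2H}ds\,dt$. Let $d_k^2$ be the part of this integral over $I_k\times I_k$, so that $\sum d_k^2\le C|h|^2_{\mathcal H}$.

Put $h_k(t)=h(k-1+t)-h(k-1)$. The fractional Sobolev–Poincaré inequality bounds the $L^{1/(1-H)}(0,1)$ norm of $h_k'-h_k(1)$ by $Cd_k$. By Hölder's inequality, the path $t\mapsto h_k(t)-th_k(1)$ has $H$-Hölder norm at most $Cd_k$. Summing over $k$ proves (12).

The increments of each component of $B^H$ are positively correlated. So $\operatorname{Var}\sum_{k=1}^n\langle l_k,Z_k(1)\rangle\le n^{2H}$ whenever $|l_k|\le1$. By duality, $\sum_{k=1}^n|h_k(1)|\le n^H|h|_{\mathcal H}$. Together with the previous bound, this proves (11) with $\Gamma_n=n^{2H-1}$.

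### Step 5: conclusion

Theorem 1(b) gives the exponent $n^{2\min(H,1-H)}$. In setting 1 with $H>1/2$, Lemma 10(c) improves it to $n^{2-2H}\log n$.

The solution $\bar u$ is stationary under integer shifts. Shifting it and the noise by any positive time gives another such solution. By uniqueness, $\bar u$ is stationary in continuous time. Finally, the path after time $t$ is a function of $(u_k,\eta_{k+1})_{k\ge\lfloor t\rfloor}$. $\square$

## 7. Proof of Theorem 4

The spectral density of $\eta$ is comparable to $|\omega|^{1-2H}$ on $[-\pi,\pi]$. So the upper bound follows from Theorem 2 for any system on the circle satisfying (C).

On $\mathbb R/2\pi\mathbb Z$ take $S(u,\zeta)=u+\phi(\zeta)$, where $\phi$ is smooth and $\phi(\zeta)=\zeta$ for $\zeta\le-1$. This system is exactly controllable in one step with controls in a compact interval. It is solidly controllable by the intermediate value theorem. A uniform initial point independent of $\eta$ gives a stationary solution, so $\mathcal D(\bar u_0)$ is uniform.

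*The case $H\le1/2$.* Take $\phi(\zeta)=\zeta$. Then $\mathbb E\cos u_n=e^{-n^{2H}/2}$, so the distance to the uniform law is at least $\frac12e^{-n^{2H}/2}$.

*The case $H>1/2$.* Take $\phi=0$ on $[0,\infty)$. Then $\mathcal D(u_n)$ has an atom at $0$ of mass at least $\mathbb P\{\eta_1,\dots,\eta_n\ge0\}$. We bound this persistence probability by a standard argument (compare [DM]).

We have
$$\operatorname{Cov}(\eta_k,B_n^H)=\tfrac12\big[k^{2H}-(k-1)^{2H}+(n-k+1)^{2H}-(n-k)^{2H}\big]\ge\tfrac14n^{2H-1}.$$
Thus $\eta_k=a_kB_n^H+\tilde\eta_k$ with $a_k\ge1/(4n)$. The vector $(\tilde\eta_k)$ is centred Gaussian and independent of $B_n^H$, and its components have variance at most $1$.

With $s=\sqrt{2\log(2n)}$, a union bound gives $\mathbb P\{\min_{k\le n}\tilde\eta_k\ge-s\}\ge1/2$. Therefore
$$\mathbb P\{\eta_1,\dots,\eta_n\ge0\}\ge\tfrac12\mathbb P\{B_n^H\ge4ns\}\ge c\exp(-Cn^{2-2H}\log n).$$
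The uniform law has no atoms, so the lower bound follows. $\square$
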